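\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all,cmtip]{xy}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{situ}[thm]{Situation}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DA}{\mathbf{DA}}
\newcommand{\RigDA}{\mathbf{RigDA}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\h}{\mathrm{h}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bGamma}{\mathbf{\Gamma}}
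\newcommand{\ct}{\mathrm{ct}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\An}{\mathrm{An}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Spa}{\mathrm{Spa}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\minus}{\smallsetminus}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Rigidity of Weil cohomology theories]{Rigidity of Weil cohomology
theories and the hard Lefschetz theorem in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Katz and Messing showed that, over a finite field, every Weil cohomology
theory with the weak Lefschetz property has the $\ell$-adic Betti numbers,
has the $\ell$-adic characteristic polynomials of correspondences, and
satisfies the hard Lefschetz theorem. We obtain these conclusions over every
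field of positive characteristic, for all mixed Weil cohomology theories that
have the weak Lefschetz property in Artin's form: the cohomology of an affine
variety vanishes above its dimension. The main step is valid in any
characteristic. We show that Artin vanishing alone provides a parallel
transport between the fibres of a family. It follows that such a theory is
determined, up to an extension of its coefficients, by its restriction to the
algebraic closure of the prime field.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $X$ be a smooth projective variety over a field $k$, and let $\HH^*$ be a
Weil cohomology theory. Three questions go back to the beginning of the
subject. Is the dimension of $\HH^i(X)$ independent of the theory? Is the
characteristic polynomial of an algebraic correspondence acting on $\HH^i(X)$
independent of the theory? Does the hard Lefschetz theorem hold for $\HH^*$?
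In Kleiman's accounts \cite{Kle68,Kle94} the first two statements are derived
from the standard conjectures. The third one is an axiom in \cite{Kle94}, and
it is still imposed next to the weak Lefschetz property in the recent work of
Barbieri-Viale and Kahn \cite[Definition 8.3.4]{BVK}.

When $k$ is algebraic over a finite field, Katz and Messing \cite{KM} deduced
from Deligne's work that the three answers are positive for every theory with
the weak Lefschetz property. Their argument rests on the Frobenius
endomorphism of $X$ and, as far as we know, no result of this kind was
available over any other field. For $\ell$-adic or crystalline cohomology one
reaches a finite field by specialization, because these theories come with
coefficients and base change theorems. An abstract theory on $k$-varieties
comes with neither. No axiom compares the cohomology of two fibres of a smooth
projective family, and it is not even clear that they have the same Betti
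numbers.

In this paper we answer the three questions over every field of positive
characteristic, for the mixed Weil cohomology theories of \cite{CD12,Ayo23}
that satisfy \emph{Artin vanishing}. By this we mean that $\HH^i(W)=0$ for
$i>\dim W$ whenever $W$ is an affine variety. The answers are again positive;
see Theorem \ref{thm:main}. The statements on Betti numbers and on the hard
Lefschetz theorem are proved with coefficients in any commutative
$\Q$-algebra, in which case the modules $\HH^i(X)$ turn out to be projective.

Theorem \ref{thm:main} is deduced from the theorem of Katz and Messing and
from a result that holds in all characteristics. Theorem \ref{thm:transport}
says that a theory with Artin vanishing automatically admits a parallel
transport between the fibres of a family, defined over an extension of its
coefficient field. This also gives Theorem \ref{thm:rigidity}, a rigidity
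statement: two such theories over an algebraically closed field are comparable
as soon as they agree over the algebraic closure of the prime field.

Two limitations should be kept in mind. First, Artin vanishing is a stronger
assumption than the one in \cite{KM}, which involves only smooth hyperplane
sections of smooth projective varieties. We use it for singular affine
varieties, and we do not know whether the weaker assumption would be enough.
Second, in characteristic zero our method reduces the three questions to the
case $k=\overline{\Q}$, but it does not answer them there.

Let us describe the argument. Given a smooth affine curve $U$, we consider
motives over $U$ that are, together with their duals, assembled from the
cohomology of smooth affine families shifted by the relative dimension. They
are modelled on the very good pairs of Beilinson \cite{Bei87} and Nori
\cite{HMS}; a motivic form of Beilinson's construction was used by Cisinski
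\cite{Cis24} to bound $\ell$-adic Betti numbers uniformly in $\ell$. The
decisive property is that a cohomology class of degree zero of such a motive
vanishes if it vanishes at one point of $U$. By duality, this is an Artin
vanishing statement for an extension by zero $j_!f_*\Q$, with $f$ smooth and
affine. This object is not given as the cohomology of an affine pair, because
$f_*$ does not commute with base change at the missing points. We show that it
is a direct summand of one. The reason is rigid analytic: the motive of an
analytified variety is compact, so it is a retract of the motive of a large
affinoid domain. Exterior powers then show that morphisms between our motives
have constant rank along $U$. Finally, we work with modules over the motivic
spectrum representing the theory, as in \cite[\S17.2]{CD19}. In that category
a general motive becomes a complex of very good ones, and the standard
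Tannakian construction of a torsor of isomorphisms \cite{Del90} can be carried
out.

Section \ref{sect:weil} fixes the definitions. The rigid analytic argument is
given in Section \ref{sect:zero}, and very good motives are introduced in
Section \ref{sect:good}. Parallel transport and rigidity are established in
Section \ref{sect:transport}, and the main theorem in Section
\ref{sect:main}.

\subsection*{Notations and conventions}$\,$

\subsubsection*{Varieties}
A variety over a field is a separated scheme of finite type. The structural
morphism of a variety $X$ is denoted by $\pi_X$.

\subsubsection*{Motives}
We write $\DA(S)$ for the $\infty$-category of \'etale motives with rational
coefficients over a scheme $S$, and $\Q$ for its unit. Its subcategory of
constructible objects is $\DA_{\ct}(S)$. We use the six operations, Verdier
duality and continuity as in \cite{Ayo14,CD19}. For $f:X\to S$ of finite type
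we set $\h_S(X)=f_*\Q$, and for $Y\subset X$ closed we let $\h_S(X,Y)$ be the
fibre of $\h_S(X)\to \h_S(Y)$. If $f$ is smooth we set
$\M_S(X)=f_{\sharp}\Q$, so that $\h_S(X)=\M_S(X)^{\vee}$. The index $S$ is
dropped over a field. Over a field, constructible motives are dualizable and
generate all motives under colimits; see, e.g., \cite[Lemma 1.12]{Ayo23}. If
$s$ is a point of $S$, we write $M_s$ for $s^*M$. The rigid analytic
counterpart of $\DA$ is denoted by $\RigDA$; our reference is \cite{AGV}.

\subsubsection*{Complexes}
The letter $A$ stands for an ordinary commutative $\Q$-algebra, and $\D(A)$
for its derived $\infty$-category, graded cohomologically. Let $C$ be a
perfect complex. If $C^{\vee}\in\D^{\leq -m}(A)$, then $C$ has Tor-amplitude
in $[m,\infty)$, and in particular $\HH^i(C)=0$ for $i<m$. Hence, if $C$ and
$C^{\vee}$ both lie in $\D^{\leq 0}(A)$, then $C$ is a finite projective
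module placed in degree zero.

\section{Weil cohomology theories with Artin vanishing}
\label{sect:weil}

In this section $k$ is any field. It will be convenient to view a cohomology
theory as a functor on motives.

\begin{dfn}
\label{dfn:weil}
A Weil cohomology theory over $k$ with coefficients in $A$ is a
colimit-preserving symmetric monoidal functor $\R:\DA(k)\to \D(A)$ such that
$\R(\Q(1))$ is concentrated in degree zero. For a motive $M$ we set
$\HH^i(M)=\HH^i(\R(M))$, and for a variety $X$ we set
$\HH^i(X)=\HH^i(\h(X))$.

We say that $\R$ satisfies Artin vanishing if $\HH^i(W)=0$ for every affine
$k$-variety $W$, smooth or not, and every $i>\dim W$.
\end{dfn}

\begin{rmk}
\label{rmk:spectrum}
By \cite[Theorems 1.16 \& 1.21]{Ayo23}, giving $\R$ amounts to giving a
presheaf of commutative algebras on smooth $k$-varieties that satisfies the
usual axioms (homotopy invariance, \'etale descent, the K\"unneth formula,
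and the expected value on $\PP^1$). We will use the following part of this
dictionary. Let $\bGamma$ be the commutative algebra in $\DA(k)$ obtained by
applying the right adjoint of $\R$ to $A$. There is a symmetric monoidal
equivalence
\begin{equation}
\label{eq:modules}
\Mod_{\bGamma}(\DA(k))\simeq \D(A)
\end{equation}
under which $\R(M)$ corresponds to $\bGamma\otimes M$. This is
\cite[Proposition 1.11]{Ayo23}, which extends \cite[Theorem 2.6.2]{CD12}.
Note also that $\R$ takes constructible motives to perfect complexes, since
they are dualizable.
\end{rmk}

\begin{rmk}
\label{rmk:stability}
Betti, de Rham and $\ell$-adic cohomology satisfy Artin vanishing; see
\cite[Expos\'e XIV]{SGA4}. If $\R$ satisfies Artin vanishing, so does
$\R(-)\otimes^{\rm L}_AA'$ for every $A$-algebra $A'$. The same is true of the
restriction of $\R$ to a subfield $k_0\subset k$, by which we mean the
composite of $\R$ with the base change functor $\DA(k_0)\to\DA(k)$.
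\end{rmk}

The next lemma allows us to work over algebraically closed fields.

\begin{lemma}
\label{lemma:closure}
Assume that $\R$ satisfies Artin vanishing, and let
$e:\Spec(\overline{k})\to\Spec(k)$ be an algebraic closure. There are a
faithfully flat $A$-algebra $A'$ and a Weil cohomology theory $\R'$ over
$\overline{k}$, with coefficients in $A'$ and satisfying Artin vanishing,
such that $\R'\circ e^*\simeq \R(-)\otimes_AA'$.
\end{lemma}

\begin{proof}
By \cite[Theorem 5.1]{Ayo23}, the algebra $e^*\bGamma$ defines a realization
functor $\R'$ with values in modules over the ring spectrum $A'=\R(e_*\Q)$.
Since $e_*e^*\bGamma\simeq\bGamma\otimes e_*\Q\simeq\bGamma\otimes_AA'$, we
have $\R'\circ e^*\simeq \R(-)\otimes_AA'$. The motive $e_*\Q$ is the filtered
colimit of the $\h(\Spec(l))$, for $l/k$ finite separable. Each of these is
self-dual and contains $\Q$ as a direct summand. By Artin vanishing in
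dimension zero, its realization is thus a faithful finite projective module.
Hence $A'$ is an ordinary ring, faithfully flat over $A$.

An affine $\overline{k}$-variety $W$ can be written
$W_0\otimes_l\overline{k}$ with $l/k$ finite and $W_0$ affine. Up to
nilpotents, $W$ is open and closed in $W_0\otimes_k\overline{k}$. So $\h(W)$
is a direct summand of $e^*\h(W_0)$, where $W_0$ is viewed as a $k$-variety.
This gives Artin vanishing for $\R'$.
\end{proof}

\begin{lemma}
\label{lemma:weak}
Assume that $k$ is algebraically closed, that $A$ is a field and that $\R$
satisfies Artin vanishing. Let $X$ be a connected smooth projective variety of
dimension $n$.
\begin{enumerate}
\item If $Y\subset X$ is a smooth ample divisor, then $\HH^i(X)\to\HH^i(Y)$ is
bijective for $i<n-1$ and injective for $i=n-1$.
\item We have $\HH^0(X)=A$, and $\HH^i(X)=0$ for $i\notin[0,2n]$.
\end{enumerate}
Consequently, $\HH^*$ restricts on smooth projective varieties to a Weil
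cohomology in the sense of \cite{Kle68} that has the weak Lefschetz property.
\end{lemma}

\begin{proof}
The dual of $\h(X,Y)$ is $\h(X\minus Y)(n)[2n]$, and its realization lies in
$\D^{\leq -n}(A)$. This proves (1). By induction on $n$, it follows that
$\HH^i(X)=0$ for $i<0$ and that $\HH^0(X)=A$. (Take for $Y$ a point if $n=1$,
and a connected hyperplane section if $n\geq 2$.) The vanishing for $i>2n$
follows by duality. The remaining axioms of \cite{Kle68} hold because $\HH^*$
induces a symmetric monoidal functor on Chow motives.
\end{proof}

\section{Artin vanishing for extensions by zero}
\label{sect:zero}

In this section $k$ is algebraically closed, and $\R$ is a Weil cohomology
theory over $k$ satisfying Artin vanishing. We fix a smooth affine curve $V$,
a dense open subset $j:U\to V$, and a smooth affine morphism $f:W\to U$ of
relative dimension $n$. We let $i:\Sigma\to V$ be the reduced complement of
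$U$. Our goal is the following estimate.

\begin{prop}
\label{prop:zero}
The complex $\R(\pi_{V,\,*}\,j_!\,f_*\Q)$ lies in $\D^{\leq n+1}(A)$.
\end{prop}

By a model of $W$ we mean an affine morphism of finite type
$g:\mathcal{W}\to V$, together with an identification of $g^{-1}(U)$ with $W$,
such that $W$ is dense in $\mathcal{W}$. A model gives cartesian squares
$$\xymatrix{W \ar[r]^-{j'} \ar[d]_-f & \mathcal{W} \ar[d]^-g &
\mathcal{W}_{\Sigma} \ar[l]_-{i'} \ar[d]^-{g_{\Sigma}}\\
U \ar[r]^-j & V & \Sigma \ar[l]_-i}$$
and a base change morphism
\begin{equation}
\label{eq:alpha}
\alpha:i^*j_*f_*\Q=i^*g_*j'_*\Q\longrightarrow
g_{\Sigma,\,*}\,i'^*j'_*\Q.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:zero}]
By Lemma \ref{lemma:model} below, we can choose a model for which $\alpha$ has
a retraction. Set $F=f_*\Q$ and $F'=g_*j'_!\Q$. Applying $g_*$ to the
localization sequence of $j'_*\Q$, we get a fibre sequence
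$$F'\longrightarrow j_*F\longrightarrow i_*g_{\Sigma,\,*}\,i'^*j'_*\Q.$$
The second arrow is the composite of $j_*F\to i_*i^*j_*F$ with $i_*\alpha$.
Since $\alpha$ has a retraction, the composite $F'\to j_*F\to i_*i^*j_*F$ is
already zero. Therefore $F'\to j_*F$ lifts to a morphism $F'\to j_!F$, which
is the identity over $U$. The functor $j_!$ is fully faithful, so this lift is
a retraction of the counit $j_!F=j_!j^*F'\to F'$.

It follows that $\pi_{V,\,*}j_!F$ is a direct summand of
$\pi_{V,\,*}F'=\h(\mathcal{W},\mathcal{W}_{\Sigma})$. The varieties
$\mathcal{W}$ and $\mathcal{W}_{\Sigma}$ are affine, of dimension at most
$n+1$ and $n$ respectively. The result now follows from Artin vanishing and
the long exact sequence of the pair.
\end{proof}

To produce the model we use the description of $i^*j_*$ by rigid analytic
motives.

\begin{rmk}
\label{rmk:rigid}
Let $B$ be a $V$-scheme of finite type, and write $j_B:B_U\to B$ and
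$i_B:B_{\Sigma}\to B$ for the inclusions. Let $B^{\rig}$ be the generic fibre
of the formal completion of $B$ along $B_{\Sigma}$. There is a symmetric
monoidal analytification functor $\An_B^*:\DA(B_U)\to\RigDA(B^{\rig})$. There
is also a functor $\chi_B:\RigDA(B^{\rig})\to\DA(B_{\Sigma})$, right adjoint
to the functor induced by taking generic fibres of smooth formal schemes. We
use two results of Ayoub, Gallauer and Vezzani.
\begin{enumerate}
\item There is a natural equivalence
$\rho_B:i_B^*j_{B,\,*}\xrightarrow{\sim}\chi_B\An_B^*$, compatible with the
exchange morphisms for inverse and direct images in $B$; see
\cite[\S3.8]{AGV}. (In characteristic zero, a comparison of this type for
tubes is the subject of \cite{AIS}.)
\item For a complete discretely valued field $K$, the unit object of
$\RigDA(\Spa(K))$ is compact; see \cite[Proposition 2.4.22]{AGV}. Hence every
dualizable object of this category is compact.
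\end{enumerate}
The hypotheses of loc.~cit.~are satisfied because the coefficients are
rational and the schemes are noetherian of finite dimension.
\end{rmk}

\begin{lemma}
\label{lemma:model}
There is a model of $W$ for which the morphism \eqref{eq:alpha} has a
retraction.
\end{lemma}

\begin{proof}
Choose a closed immersion $W\subset\Aff^N_U$ with coordinates
$x_1,\ldots,x_N$. For $r\geq0$, let $\mathcal{W}_r$ be the closure of $W$ in
the total space of the vector bundle $\mathcal{O}_V(r\Sigma)^{\oplus N}$. This
is a model of $W$. We show that it has the required property for all large
$r$. As $\Sigma$ is finite, it is enough to construct the retraction over one
point of $\Sigma$. Let $K$ be the completion of the function field of $V$ at
this point, let $\varpi$ be a uniformizer, and let $W^{\an}$ be the
analytification of $W_K$. The part of $\mathcal{W}_r^{\rig}$ lying over
$\Spa(K)$ is the affinoid domain
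$$W_r=\{\,|x_1|,\ldots,|x_N|\leq|\varpi|^{-r}\,\}\subset W^{\an}.$$
These domains form an increasing open cover of $W^{\an}$, so that
$$\M(W^{\an})\simeq\colim_r\,\M(W_r)$$
in $\RigDA(\Spa(K))$. The left hand side is the analytification of the
dualizable motive $\M(W_K)$, and hence it is compact by Remark
\ref{rmk:rigid}(2). Therefore $\M(W_r)\to\M(W^{\an})$ has a section for all
large $r$.

Fix such an $r$, and take $\mathcal{W}=\mathcal{W}_r$. The functor $\An_V^*$
factors through motives over the generic points of $U$, where $\M_U(W)$
becomes dualizable. So $\An_V^*f_*\Q$ is the dual of $\M(W^{\an})$, and the
exchange morphism $\beta:\An_V^*f_*\Q\to g^{\rig}_*\Q$ is the dual of
$\M(W_r)\to\M(W^{\an})$. Thus $\beta$ has a retraction. By Remark
\ref{rmk:rigid}(1), we have a commutative square
$$\xymatrix@C=4pc{i^*j_*f_*\Q \ar[r]^-{\alpha} \ar[d]_-{\rho_V}^-{\sim} &
g_{\Sigma,\,*}\,i'^*j'_*\Q \ar[d]^-{\rho_{\mathcal{W}}}\\
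\chi_V\An_V^*f_*\Q \ar[r]^-{\chi_V(\beta)} &
\chi_V\,g^{\rig}_*\Q\simeq g_{\Sigma,\,*}\,\chi_{\mathcal{W}}\Q.}$$
The composite through the lower left corner has a retraction, and hence so
does $\alpha$.
\end{proof}

\section{Very good motives}
\label{sect:good}

No cohomology theory is involved in this section. We let $S$ be a variety over
an algebraically closed field.

\begin{dfn}
\label{dfn:good}
Let $\mathcal{A}(S)\subset\DA_{\ct}(S)$ be the smallest full subcategory that
is closed under extensions and contains the motives $\h_S(W)(m)[n]$, where
$m\in\Z$ and $W\to S$ is smooth and affine, of relative dimension $n$, with
$\M_S(W)$ dualizable. All objects of $\mathcal{A}(S)$ are dualizable.

A motive $M$ is very good if both $M$ and $M^{\vee}$ belong to
$\mathcal{A}(S)$. We denote by $\mathcal{T}(S)$ the thick stable subcategory
of $\DA_{\ct}(S)$ generated by the very good motives.
\end{dfn}

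\begin{rmk}
\label{rmk:good}
The formation of $\M_S(W)$ commutes with base change and takes fibre products
to tensor products. When these motives are dualizable, the same is true of
their duals. It follows that very good motives are stable under tensor
products, duals, Tate twists and arbitrary inverse images.
\end{rmk}

\begin{prop}
\label{prop:generation}
Let $f:X\to S$ be smooth and projective. Every closed point $s$ of $S$ has an
open neighbourhood over which $\h_S(X)$ lies in the stable subcategory
generated by the very good motives.
\end{prop}

\begin{proof}
We may assume that $X$ is closed in $\PP^N_S$ and has pure relative dimension
$n$, and we argue by induction on $n$. If $n=0$, then $\h_S(X)$ is self-dual
and hence very good. Let $n>0$. By Bertini's theorem, after shrinking $S$
around $s$, there are hyperplane sections $Y$ and $Z$ of $X$ such that $Y$,
$Z$ and $Y\cap Z$ are smooth over $S$ of the expected relative dimensions. Set
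$$M=\h_S(X\minus Z,Y\minus Z)[n].$$
The Gysin sequences show that $\h_S(X)$ lies in the stable subcategory
generated by $M$ and by Tate twists of $\h_S(Y)$, $\h_S(Z)$ and
$\h_S(Y\cap Z)$. So it is enough to prove that $M$ is very good.

The $S$-schemes $X\minus Z$, $Y\minus Z$, $X\minus Y$ and $Z\minus Y$ are
smooth and affine. Their motives are dualizable, again by the Gysin sequences.
The fibre sequence
$$\h_S(Y\minus Z)[n-1]\to M\to\h_S(X\minus Z)[n]$$
shows that $M\in\mathcal{A}(S)$. Let $u:X\minus Y\to X$ and $z:Z\to X$ be the
inclusions. The natural morphism $z^*(-)\otimes z^!\Q\to z^!(-)$ is invertible
on $\Q$. It is also invertible on the direct image of $\Q$ from $Y$, because
$Y$ is transverse to $Z$. Hence $z^!u_!\Q\simeq z^*u_!\Q(-1)[-2]$, and the
localization sequence of $u_!\Q$ along $Z$ gives a fibre sequence
$$\h_S(X,Y)[n]\to M\to\h_S(Z,Y\cap Z)(-1)[n-1].$$
The duals of the outer terms are $\h_S(X\minus Y)(n)[n]$ and
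$\h_S(Z\minus Y)(n)[n-1]$. Thus $M^{\vee}\in\mathcal{A}(S)$.
\end{proof}

\begin{cor}
\label{cor:continuity}
Let $k_0\subset k$ be algebraically closed fields, and let $O$ run through the
finitely generated $k_0$-subalgebras of $k$. Then the functor
$$\colim_O\,\mathcal{T}(\Spec(O))\to\DA_{\ct}(k)$$
is an equivalence.
\end{cor}

\begin{proof}
By continuity, the functor is fully faithful and its image is a thick
subcategory. By de Jong's theorem \cite{dJ}, the category $\DA_{\ct}(k)$ is
generated as a thick subcategory by the Tate twists of the motives $\h(X)$,
with $X$ smooth and projective. Such an $X$ descends to a smooth projective
scheme over some $O$. By Proposition \ref{prop:generation}, its motive lies in
$\mathcal{T}(\Spec(O[a^{-1}]))$ for some nonzero $a\in O$.
\end{proof}

\section{Parallel transport and rigidity}
\label{sect:transport}

We keep the assumptions of Section \ref{sect:zero}: the field $k$ is
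algebraically closed, and $\R$ is a Weil cohomology theory over $k$, with
coefficients in $A$, that satisfies Artin vanishing. The main result of this
section is the following.

\begin{thm}
\label{thm:transport}
Assume that $A$ is a field. Let $S$ be a connected $k$-variety and let
$s,t\in S(k)$. There are a field extension $E/A$ and isomorphisms of graded
vector spaces
$$\HH^*(M_s)\otimes_AE\xrightarrow{\sim}\HH^*(M_t)\otimes_AE,$$
natural in $M\in\mathcal{T}(S)$ and compatible with shifts and tensor
products. They are the identity on motives pulled back from $k$.
\end{thm}

The proof takes place over a curve, in the following setting.

\begin{situ}
\label{situ:curve}
Let $U$ be a smooth connected affine curve over $k$, and set $\pi=\pi_U$. With
$\bGamma$ as in Remark \ref{rmk:spectrum}, consider the $A$-linear symmetric
monoidal $\infty$-category
$$\mathcal{C}=\Mod_{\pi^*\bGamma}(\DA(U)).$$
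For $M\in\DA(U)$, we write $M_{\bGamma}=\pi^*\bGamma\otimes M$. Using
\eqref{eq:modules}, we have a functor $\pi_*:\mathcal{C}\to\D(A)$ and, for
every $s\in U(k)$, a symmetric monoidal functor
$(-)_s:\mathcal{C}\to\D(A)$. They satisfy
\begin{equation}
\label{eq:projection}
(M_{\bGamma})_s\simeq\R(M_s)\qquad\text{and}\qquad
\pi_*(M_{\bGamma})\simeq\R(\pi_*M).
\end{equation}
The second equivalence is a projection formula. It holds because $\pi_*$
preserves colimits and $\bGamma$ is a colimit of dualizable motives.

We denote by $\mathcal{G}\subset\mathcal{C}$ the smallest full subcategory
that contains the $M_{\bGamma}$, for $M$ very good, and is closed under
extensions and retracts. By Remark \ref{rmk:good}, its objects are dualizable,
and it is stable under tensor products and duals. It is therefore stable under
exterior powers. We denote by $\langle\mathcal{G}\rangle$ the stable
subcategory generated by $\mathcal{G}$.
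\end{situ}

\begin{prop}
\label{prop:three}
In Situation \ref{situ:curve}, let $P,Q\in\mathcal{G}$ and $s\in U(k)$.
\begin{enumerate}
\item The complex $P_s$ is a finite projective module placed in degree zero.
\item We have $\Hom(P,Q[m])=0$ for $m\geq2$.
\item The map $\Hom(P,Q)\to\Hom_A(P_s,Q_s)$ is injective.
\end{enumerate}
\end{prop}

\begin{proof}
We have $\Hom(P,Q[m])=\HH^m(\pi_*(P^{\vee}\otimes Q))$ and
$P^{\vee}\otimes Q\in\mathcal{G}$. So it suffices to prove the following three
statements for every $P\in\mathcal{G}$:
\begin{itemize}
\item[(a)] $P_s\in\D^{\leq0}(A)$;
\item[(b)] $\pi_*P\in\D^{\leq1}(A)$;
\item[(c)] the fibre of $\pi_*P\to P_s$ has no cohomology in degrees $\leq0$.
\end{itemize}
(For (1), apply (a) to $P$ and to $P^{\vee}$.) These statements are stable
under extensions and retracts. We may thus assume that $P=M_{\bGamma}$ with
$M$ very good, and use \eqref{eq:projection}.

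Let $\h_U(W)(m)[n]$ be one of the generators of $\mathcal{A}(U)$. Its fibre at
$s$ is $\h(W_s)(m)[n]$, and its direct image by $\pi$ is $\h(W)(m)[n]$. The
varieties $W_s$ and $W$ are affine, of dimension at most $n$ and $n+1$. Since
$M\in\mathcal{A}(U)$, Artin vanishing gives (a) and (b).

For (c), let $\overline{U}$ be the smooth compactification of $U$, and set
$U^{\circ}=U\minus\{s\}$ and $V=\overline{U}\minus\{s\}$. The curve $V$ is
affine. Consider the open immersions
$$\xymatrix{U^{\circ}\ar[r]^-j\ar[d]_-w & V\ar[d]^-{\overline{w}}\\
U\ar[r]^-{\overline{j}} & \overline{U}.}$$
The fibre of $\pi_*M\to M_s$ is $\pi_*w_!w^*M$. Since $M$ is dualizable, its
Verdier dual is $M^{\vee}(1)[2]$. Moreover
$\overline{j}_!w_*\simeq\overline{w}_*j_!$, as one checks on the open cover
$\overline{U}=U\cup V$. We deduce that
$$(\pi_*w_!w^*M)^{\vee}\simeq\pi_!w_*w^*M^{\vee}(1)[2]
\simeq\pi_{V,\,*}\,j_!\,w^*M^{\vee}(1)[2].$$
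Now $w^*M^{\vee}$ belongs to $\mathcal{A}(U^{\circ})$. By Proposition
\ref{prop:zero}, the functor $\R\circ\pi_{V,\,*}\circ j_!$ sends the
generators of $\mathcal{A}(U^{\circ})$, and hence all its objects, to
$\D^{\leq1}(A)$. So the dual of the perfect complex $\R(\pi_*w_!w^*M)$ lies in
$\D^{\leq-1}(A)$. This gives (c).
\end{proof}

For a map $\delta:L\to L'$ of finite projective $A$-modules, we denote by
$I_r(\delta)$ the ideal of $r\times r$ minors, that is, the image of the map
$\bigwedge^rL\otimes(\bigwedge^rL')^{\vee}\to A$ defined by $\delta$.

\begin{cor}
\label{cor:minors}
In Situation \ref{situ:curve}, let $d:P\to Q$ be a morphism in $\mathcal{G}$.
Then the ideals $I_r(d_s)$ do not depend on $s\in U(k)$.
\end{cor}

\begin{proof}
Let $s,t\in U(k)$ and set $A'=A/I_r(d_s)$. The theory
$\R(-)\otimes^{\rm L}_AA'$ satisfies Artin vanishing by Remark
\ref{rmk:stability}. Extension of scalars takes $d$ to a morphism $d'$ in the
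category $\mathcal{G}$ of this new theory. The morphism $\bigwedge^rd'$
vanishes at $s$. By Proposition \ref{prop:three}(3) it is zero, and so it
vanishes at $t$. This means that $I_r(d_t)\subset I_r(d_s)$, and we conclude
by symmetry.
\end{proof}

\begin{lemma}
\label{lemma:complex}
In Situation \ref{situ:curve}, every $N\in\langle\mathcal{G}\rangle$ admits a
finite filtration
$$0=N^{\geq b+1}\to N^{\geq b}\to\cdots\to N^{\geq a}=N$$
whose graded pieces have the form $P^i[-i]$ with $P^i\in\mathcal{G}$. If
$d^i:P^i\to P^{i+1}$ are the connecting morphisms, then, for every
$s\in U(k)$, the cohomology of $N_s$ is that of the complex of finite
projective modules $(P^{\bullet}_s,d^{\bullet}_s)$.
\end{lemma}

\begin{proof}
For classes of objects $\mathcal{X}$ and $\mathcal{Y}$, let
$\mathcal{X}*\mathcal{Y}$ be the class of objects $N$ fitting in a fibre
sequence $X\to N\to Y$ with $X\in\mathcal{X}$ and $Y\in\mathcal{Y}$. This
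operation is associative by \cite[Lemme 1.3.10]{BBD}. Every object of
$\langle\mathcal{G}\rangle$ lies in some
$\mathcal{G}[c_1]*\cdots*\mathcal{G}[c_r]$.

If $c>c'$, an object of $\mathcal{G}[c]*\mathcal{G}[c']$ is the fibre of a
morphism $P'[c']\to P[c+1]$ with $P,P'\in\mathcal{G}$. This morphism is zero
by Proposition \ref{prop:three}(2). Thus
$\mathcal{G}[c]*\mathcal{G}[c']\subset\mathcal{G}[c']*\mathcal{G}[c]$, and we
can reorder the $c_m$'s increasingly. Equal terms can be merged because
$\mathcal{G}$ is closed under extensions. This gives the filtration. By
Proposition \ref{prop:three}(1), the first page of the spectral sequence of
the filtered complex $N_s$ has a single row, which is
$(P^{\bullet}_s,d^{\bullet}_s)$.
\end{proof}

\begin{cor}
\label{cor:ranks}
In Situation \ref{situ:curve}, assume that $A$ is a field, and let
$u:N\to N'$ be a morphism in $\langle\mathcal{G}\rangle$. For every $i$, the
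rank of $\HH^i(u_s)$ does not depend on $s\in U(k)$.
\end{cor}

\begin{proof}
Apply Corollary \ref{cor:minors} to the $d^i$'s and to the identities of the
$P^i$'s in Lemma \ref{lemma:complex}. We find that $\dim\HH^i(N_s)$ is
independent of $s$ for every $N\in\langle\mathcal{G}\rangle$. Let $r_i(s)$ be
the rank of $\HH^i(u_s)$ and let $C$ be the cofibre of $u$. Then
$$r_i(s)+r_{i+1}(s)=\dim\HH^i(N'_s)+\dim\HH^{i+1}(N_s)-\dim\HH^i(C_s)$$
is independent of $s$. Since $r_i(s)=0$ for $i\ll0$, the result follows by
induction on $i$.
\end{proof}

We are now in a position to construct the parallel transport.

\begin{proof}[Proof of Theorem \ref{thm:transport}]
Two closed points of an irreducible variety lie on an irreducible curve
\cite[\S6]{Mum}. Hence $s$ and $t$ are linked by a chain of images of smooth
connected affine curves. By Remark \ref{rmk:good}, we may assume that $S=U$ is
as in Situation \ref{situ:curve}. For $M\in\mathcal{T}(U)$, the object
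$M_{\bGamma}$ is a retract of an object of $\langle\mathcal{G}\rangle$. So it
is enough to compare the two symmetric monoidal functors
$N\mapsto\HH^*(N_s)$ and $N\mapsto\HH^*(N_t)$ on the homotopy category of
$\langle\mathcal{G}\rangle$, which is essentially small and rigid.

Let $\mathcal{I}$ be the category of pairs $(N,v)$ with
$N\in\langle\mathcal{G}\rangle$ and $v\in\HH^0(N_s)$. It is cofiltered:
products are given by direct sums, and two parallel morphisms are equalized on
the fibre of their difference, to which $v$ lifts. Set
$$B^*=\colim_{(N,v)\in\mathcal{I}^{\op}}\HH^*(N_t^{\vee}).$$
The tensor product of pairs makes $B^*$ a graded-commutative $A$-algebra,
whose unit comes from the pair $(\one,1)$. We need two properties of $B^*$.

First, $B^m=0$ for $m>0$. Indeed, with the notation of Lemma
\ref{lemma:complex}, every $v\in\HH^0(N_s)$ lifts to $\HH^0(N^{\geq0}_s)$, and
the dual of $N^{\geq0}_t$ lies in $\D^{\leq0}(A)$. It follows that the
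projection $B^*\to B^0$ is a ring homomorphism.

Second, $B^0\neq0$. Otherwise the unit would vanish at some stage of the
colimit. There would then be a morphism $u:(N,v)\to(\one,1)$ in $\mathcal{I}$
with $\HH^0(u_t)=0$. Since $\HH^0(u_s)$ sends $v$ to $1$, this contradicts
Corollary \ref{cor:ranks}.

For $(N,v)\in\mathcal{I}$, the canonical map $\HH^*(N_t^{\vee})\to B^*$
corresponds to an element $\theta(v)$ of degree zero in
$\HH^*(N_t)\otimes_AB^*$. By construction, $\theta$ is natural in $N$, unital
and multiplicative. It is $A$-linear, by naturality with respect to scalars
and to the sum and the two projections $N\oplus N\to N$. Using shifts, we
extend it to a monoidal natural transformation
$$\theta:\HH^*(N_s)\to\HH^*(N_t)\otimes_AB^*.$$
Let $E$ be a residue field of $B^0$. Composing with $B^*\to B^0\to E$ gives a
monoidal natural transformation
$\HH^*(N_s)\otimes_AE\to\HH^*(N_t)\otimes_AE$ that preserves degrees. It is
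invertible because all objects $N$ are dualizable. Finally, if $M$ is pulled
back from $k$, then $M_{\bGamma}$ is a finite sum of shifts of $\one$ by
\eqref{eq:modules}, and $\theta$ is the identity by naturality.
\end{proof}

\begin{cor}
\label{cor:families}
Let $S$ be a connected $k$-variety, let $X\to S$ be a smooth projective
morphism, and let $s,t\in S(k)$.
\begin{enumerate}
\item If all the $A$-modules $\HH^i(X_s)$ are projective, so are all the
$\HH^i(X_t)$.
\item Assume that $A$ is a field, and let $u:\h_S(X)\to\h_S(X)(m)[2m]$ be a
morphism. Then $u_s$ and $u_t$ have the same rank on $\HH^i$. In particular,
$\dim\HH^i(X_s)=\dim\HH^i(X_t)$. If $m=0$, then $u_s$ and $u_t$ also have the
same characteristic polynomial on $\HH^i$.
\end{enumerate}
\end{cor}

\begin{proof}
Since $S$ is connected, it is enough to prove the statements on the members of
a cover of $S$ by connected open subsets. By Proposition
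\ref{prop:generation}, we may assume that $\h_S(X)$ lies in the stable
subcategory generated by the very good motives. Then (2) follows from Theorem
\ref{thm:transport}.

For (1), we reduce as above to Situation \ref{situ:curve}, and we apply Lemma
\ref{lemma:complex} to $N=\h_U(X)_{\bGamma}$. A bounded complex of finite
projective modules has projective cohomology if and only if all its
differentials have projective cokernels. This is the case if and only if all
their ideals of minors are generated by idempotents. By Corollary
\ref{cor:minors}, the last condition does not depend on the point.
\end{proof}

The following rigidity statement is not needed for the main theorem, but it
explains why the problem lives over the prime field.

\begin{thm}
\label{thm:rigidity}
Let $k_0\subset k$ be algebraically closed fields, of any characteristic. Let
$\R$ and $\R'$ be Weil cohomology theories over $k$, with coefficients in the
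same field $A$, that satisfy Artin vanishing. Assume that their restrictions
to $k_0$ are equivalent. Then there are a field extension $E/A$ and
isomorphisms of graded vector spaces
$$\HH^*(\R(M))\otimes_AE\xrightarrow{\sim}\HH^*(\R'(M))\otimes_AE,$$
natural in $M\in\DA_{\ct}(k)$ and compatible with shifts and tensor products,
which extend the given equivalence.
\end{thm}

\begin{proof}
Let $O\subset k$ be a finitely generated $k_0$-subalgebra, and choose a
$k_0$-point of $\Spec(O)$. The connected $k$-variety
$\Spec(O\otimes_{k_0}k)$ then has two distinguished $k$-points: the point $s$
coming from this choice, and the point $\eta$ coming from the inclusion
$O\subset k$. For $M\in\mathcal{T}(\Spec(O))$, the motive $M_s$ is defined
over $k_0$. Theorem \ref{thm:transport}, applied to $\R$ and to $\R'$, gives a
field $E_O$ and isomorphisms
$$\HH^*(\R(M_{\eta}))_{E_O}\simeq\HH^*(\R(M_s))_{E_O}\simeq
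\HH^*(\R'(M_s))_{E_O}\simeq\HH^*(\R'(M_{\eta}))_{E_O}$$
with the required compatibilities. Call their composite $\theta_O$.

Choose an ultrafilter on the directed set of the $O$'s that contains all final
segments, and let $E$ be the ultraproduct of the $E_O$'s. By Corollary
\ref{cor:continuity}, every object and every morphism of $\DA_{\ct}(k)$ comes
from $\mathcal{T}(\Spec(O))$ for all large $O$, and two such descents agree
for all large $O$. The cohomology groups involved are finite dimensional. So
the ultraproduct of the $\theta_O$'s is well defined and has the stated
properties.
\end{proof}

\section{The hard Lefschetz theorem}
\label{sect:main}

We now answer the three questions of the introduction in positive
characteristic.

\begin{thm}
\label{thm:main}
Let $k$ be a field of characteristic $p>0$, let $\ell\neq p$ be a prime, and
let $A$ be a commutative $\Q$-algebra. Let $\R$ be a Weil cohomology theory
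over $k$, with coefficients in $A$, that satisfies Artin vanishing. Let $X$ be
a smooth projective $k$-variety of pure dimension $n$.
\begin{enumerate}
\item For every $i$, the $A$-module $\HH^i(X)$ is finite projective, of rank
$\dim\HH^i_{\et}(X_{\overline{k}},\Q_{\ell})$.
\item For every ample line bundle $\mathcal{L}$ on $X$ and every $i\geq0$, the
map
$$c_1(\mathcal{L})^i:\HH^{n-i}(X)\to\HH^{n+i}(X)(i)$$
is an isomorphism.
\item Assume that $A$ is a field, and let $\gamma\in\CH^n(X\times X)_{\Q}$.
The characteristic polynomial of $\gamma$ on $\HH^i(X)$ has rational
coefficients, and it is equal to the characteristic polynomial of $\gamma$ on
$\HH^i_{\et}(X_{\overline{k}},\Q_{\ell})$.
\end{enumerate}
\end{thm}

The proof is a reduction to the following result of \cite{KM}, which in turn
relies on Deligne's theorems \cite{Del74,Del80}.

\begin{thm}[Katz--Messing]
\label{thm:KM}
Let $\HH^*$ be a Weil cohomology for smooth projective varieties over
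$\overline{\F}_p$, in the sense of \cite{Kle68}, with coefficients in a field
of characteristic zero. Assume that it has the weak Lefschetz property. Then
the three assertions of Theorem \ref{thm:main} hold for $\HH^*$. In
particular, if $X$ is defined over $\F_q$, the eigenvalues of its Frobenius
endomorphism on $\HH^i(X)$ are $q$-Weil numbers of weight $i$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assertions (1) and (2) can be checked after a faithfully flat extension of
$A$, and assertion (3) after an extension of fields. By Lemma
\ref{lemma:closure}, followed in case (3) by the passage to a residue field of
$A'$, we may assume that $k$ is algebraically closed. Let
$k_0=\overline{\F}_p\subset k$.

Choose a finitely generated $k_0$-subalgebra $O\subset k$ over which $X$
descends to a smooth projective scheme $\mathcal{X}_0$, and $\mathcal{L}$ to a
relatively ample line bundle. By continuity, we may also assume that $\gamma$
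descends to an endomorphism of $\h_{\Spec(O)}(\mathcal{X}_0)$. Let
$\mathcal{X}\to S$ be the base change of $\mathcal{X}_0\to\Spec(O)$ along
$k_0\subset k$. The $k$-variety $S$ is connected. The inclusion $O\subset k$
defines a point $\eta\in S(k)$ with $\mathcal{X}_{\eta}=X$. Any $k_0$-point of
$\Spec(O)$ defines a point $s\in S(k)$ at which the variety, the line bundle
and the correspondence all come from $k_0$.

\subsubsection*{Step 1: the case where $A$ is a field}
The restriction of $\R$ to $k_0$ satisfies Artin vanishing by Remark
\ref{rmk:stability}. By Lemma \ref{lemma:weak} and Theorem \ref{thm:KM}, the
three assertions hold for $\mathcal{X}_s$. We apply Corollary
\ref{cor:families}(2) to the identity, to the powers of $c_1(\mathcal{L})$
and to $\gamma$. It shows that the Betti numbers, the ranks of the Lefschetz
maps and the characteristic polynomials of $\gamma$ are the same at $s$ and at
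$\eta$. The same corollary applies to $\ell$-adic cohomology. Hence the three
assertions hold for $X$.

\subsubsection*{Step 2: projectivity}
Now let $A$ be arbitrary. We show that the modules $\HH^i(X)$ are projective.
By Corollary \ref{cor:families}(1), it is enough to show this for the modules
$\HH^i(\mathcal{X}_s)$. This is a condition on the ideals of minors of a
bounded complex of finite projective modules, so we may assume that $A$ is
local, with residue field $\kappa$.

Represent $\R(\h(\mathcal{X}_s))$ by a bounded complex $(C^{\bullet},d)$ of
finite free modules with $d\otimes\kappa=0$. The variety $\mathcal{X}_s$ is
defined over a finite field, and its Frobenius endomorphism is represented by
a chain map $\phi$. Let $p_i\in A[T]$ be the characteristic polynomial of
$\phi$ on $C^i$. We apply Theorem \ref{thm:KM} to the restriction of
$\R(-)\otimes^{\rm L}_A\kappa$ to $k_0$. It shows that the roots of the image
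of $p_i$ in $\kappa[T]$ have weight $i$. The images of $p_i$ and $p_{i+1}$ are
thus coprime, so that $p_i(\phi)$ is invertible on $C^{i+1}$. On the other
hand,
$$p_i(\phi)\circ d^i=d^i\circ p_i(\phi)=0$$
by the Cayley--Hamilton theorem. Therefore $d=0$, and the
$\HH^i(\mathcal{X}_s)$ are free.

\subsubsection*{Step 3: end of the proof}
The perfect complex $\R(\h(X))$ has projective cohomology, so it is the direct
sum of its shifted cohomology modules. These modules are therefore finite, and
their formation commutes with every change of coefficients. Their ranks can be
computed, and the bijectivity in (2) can be tested, over the residue fields of
$A$. We conclude by Step 1.
\end{proof}

\begin{rmk}
\label{rmk:zero}
Step 1 uses the characteristic only through Theorem \ref{thm:KM}. Let $k$ be
algebraically closed of characteristic zero, and let $\R$ be a theory over $k$
with Artin vanishing and with coefficients in a field. The same argument shows
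that the three assertions of Theorem \ref{thm:main} hold for $\R$ if they hold
for its restriction to $\overline{\Q}$. By Theorem \ref{thm:rigidity}, if
$k=\mathbb{C}$ and this restriction is Betti cohomology, then the cohomology
functor of $\R$ becomes isomorphic to Betti cohomology after an extension of
the coefficients. We have no substitute for the Frobenius endomorphism over
$\overline{\Q}$, and the three questions remain open there.
\end{rmk}

\begin{thebibliography}{BBD82}

\bibitem[AGV22]{AGV}
J.~Ayoub, M.~Gallauer and A.~Vezzani,
\emph{The six-functor formalism for rigid analytic motives},
Forum Math. Sigma \textbf{10} (2022), e61.

\bibitem[AIS17]{AIS}
J.~Ayoub, F.~Ivorra and J.~Sebag,
\emph{Motives of rigid analytic tubes and nearby motivic sheaves},
Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{50} (2017), 1335--1382.

\bibitem[Ayo14]{Ayo14}
J.~Ayoub,
\emph{La r\'ealisation \'etale et les op\'erations de Grothendieck},
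Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{47} (2014), 1--145.

\bibitem[Ayo23]{Ayo23}
J.~Ayoub,
\emph{Weil cohomology theories and their motivic Hopf algebroids},
arXiv version of December 2023.

\bibitem[BBD82]{BBD}
A.~Beilinson, J.~Bernstein and P.~Deligne,
\emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[Bei87]{Bei87}
A.~Beilinson,
\emph{On the derived category of perverse sheaves},
in: $K$-theory, arithmetic and geometry, Lecture Notes in Math. 1289,
Springer, 1987, 27--41.

\bibitem[BVK24]{BVK}
L.~Barbieri-Viale and B.~Kahn,
\emph{Universal Weil cohomology}, arXiv:2401.14127.

\bibitem[CD12]{CD12}
D.-C.~Cisinski and F.~D\'eglise,
\emph{Mixed Weil cohomologies}, Adv. Math. \textbf{230} (2012), 55--130.

\bibitem[CD19]{CD19}
D.-C.~Cisinski and F.~D\'eglise,
\emph{Triangulated categories of mixed motives},
Springer Monographs in Mathematics, Springer, 2019.

\bibitem[Cis24]{Cis24}
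D.-C.~Cisinski,
\emph{Uniform approximation of Betti numbers}, arXiv:2404.05104.

\bibitem[Del74]{Del74}
P.~Deligne, \emph{La conjecture de Weil. I},
Publ. Math. IH\'ES \textbf{43} (1974), 273--307.

\bibitem[Del80]{Del80}
P.~Deligne, \emph{La conjecture de Weil. II},
Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem[Del90]{Del90}
P.~Deligne, \emph{Cat\'egories tannakiennes},
in: The Grothendieck Festschrift II, Progr. Math. 87, Birkh\"auser, 1990,
111--195.

\bibitem[dJ96]{dJ}
A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations},
Publ. Math. IH\'ES \textbf{83} (1996), 51--93.

\bibitem[HMS17]{HMS}
A.~Huber and S.~M\"uller-Stach, \emph{Periods and Nori motives},
Ergeb. Math. Grenzgeb. (3) 65, Springer, 2017.

\bibitem[Kle68]{Kle68}
S.~Kleiman, \emph{Algebraic cycles and the Weil conjectures},
in: Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, 1968,
359--386.

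\bibitem[Kle94]{Kle94}
S.~Kleiman, \emph{The standard conjectures},
in: Motives, Proc. Sympos. Pure Math. 55, Part 1, Amer. Math. Soc., 1994,
3--20.

\bibitem[KM74]{KM}
N.~Katz and W.~Messing,
\emph{Some consequences of the Riemann hypothesis for varieties over finite
fields}, Invent. Math. \textbf{23} (1974), 73--77.

\bibitem[Mum70]{Mum}
D.~Mumford, \emph{Abelian varieties}, Oxford University Press, 1970.

\bibitem[SGA4]{SGA4}
M.~Artin, A.~Grothendieck and J.-L.~Verdier,
\emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, Tome 3,
Lecture Notes in Math. 305, Springer, 1973.

\end{thebibliography}

\end{document}
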